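\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{rem}[teo]{Remark}
\newtheorem{ese}[teo]{Example}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Sp{\mathbb S}
\newcommand\D{\mathbb D}
\newcommand\e{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Multiplicity of eigenvalues]{On the multiplicity of eigenvalues in planar domains with small holes and on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the eigenvalue problems
\[
\begin{cases}-\Delta u=\lambda u&\mbox{in }\Omega,\\ u=0&\mbox{on }\partial\Omega,\end{cases}
\qquad\mbox{and}\qquad -\Delta_gu+Wu=\lambda u\quad\mbox{on }\Sp^2,
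\]
where $\Omega\subset\R^2$ is a smooth bounded domain, $g$ is a metric and $W$ is a potential. The classical bounds for the multiplicity of the $k$-th eigenvalue are close to $2k$, while the classical examples reach the order $\sqrt k$.

Using small holes as point sources, together with degree theory, we construct for every $k\ge3$ a planar domain whose $k$-th eigenvalue has multiplicity $k$. On the sphere we prove that the largest possible multiplicity is exactly $k$.
\end{abstract}

\maketitle

\section{Introduction and main results}

How degenerate an eigenvalue can be is one of the basic questions in the spectral geometry of surfaces. We study it for the fixed membrane
\begin{equation}\label{mem}
\begin{cases}-\Delta u=\lambda u&\mbox{in }\Omega,\\ u=0&\mbox{on }\partial\Omega,\end{cases}
\end{equation}
where $\Omega\subset\R^2$ is smooth, bounded and connected, and for the Schr\"odinger operator
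\begin{equation}\label{sph}
-\Delta_gu+Wu=\lambda u\quad\mbox{on }\Sp^2,
\end{equation}
where $g$ is a smooth metric and $W$ is a smooth real function. In both cases the eigenvalues are $\lambda_1<\lambda_2\le\lambda_3\le\cdots$, and $\mult(\lambda_k)$ is the dimension of the eigenspace of $\lambda_k$.

Cheng \cite{Ch} discovered that in dimension two $\mult(\lambda_k)$ is bounded in terms of $k$ and of the topology alone. His bound was improved by Besson \cite{Be} and then by Nadirashvili \cite{Na}, who obtained $2k-1$ in genus zero. The best bounds that we know of go back to \cite{HHN,HMN}. We state them in the form proved in the monograph \cite{BH}, which also surveys the subject.

\smallskip\noindent\textbf{Theorem A.} \emph{Let $k\ge3$. Then $\mult(\lambda_k)\le2k-3$ for \eqref{sph}, and also for \eqref{mem} if $\Omega$ is simply connected. For a general $\Omega$ one has $\mult(\lambda_k)\le2k-2$.}
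\smallskip

These bounds rest on Courant's nodal domain theorem and on Euler's formula. Much less is known in the opposite direction.
\begin{itemize}
\item For $k=2$ the optimal bound is $3$. It is attained by the round sphere and by some multiply connected planar domains (see \cite{HHN97,HHJL}).
\item On the round sphere the eigenvalue of rank $k=l^2+1$ has multiplicity $2l+1\sim2\sqrt k$.
\item For a \emph{fixed} operator \eqref{sph}, the remainder estimate in Weyl's law gives $\mult(\lambda_k)=O(\sqrt k)$.
\item On closed manifolds of dimension at least three there is no bound at all (Colin de Verdi\`ere \cite{CdV87}).
\end{itemize}
We are not aware of earlier examples, for \eqref{mem} or \eqref{sph}, that exceed the order $\sqrt k$. So even the order of magnitude is at stake in the question
\begin{equation}\label{quest}
\hbox{\em what is the largest possible value of $\mult(\lambda_k)$?}
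\end{equation}

Our starting point is the work of Grossi and Luo \cite{GL} on the critical points of solutions in a domain with a small hole $B(P,\e)$. In the plane they show that, near the hole,
\begin{equation}\label{GLexp}
u_\e(x)=u_0(x)-\big(u_0(P)+o(1)\big)\frac{\log|x-P|}{\log\e}+o(1),
\end{equation}
where $u_0$ is the solution without the hole. Thus the hole acts as a point source of strength $-2\pi u_0(P)/|\log\e|$. This reduces their problem to finding a nondegenerate zero of a finite dimensional map, and by degree theory the zero survives for small $\e$. We apply this scheme with many holes, to a map whose zeros are multiple eigenvalues. Let $\D$ be the unit disc.

\begin{teo}\label{T1}
Let $k\ge3$ and $\delta>0$. There are finitely many disjoint closed discs $\overline{B(P_j,\e_j)}\subset\D$, with $\sum_j\e_j<\delta$, such that the eigenvalues of \eqref{mem} in $\Omega=\D\setminus\bigcup_j\overline{B(P_j,\e_j)}$ satisfy
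\[
\lambda_{k-1}<\lambda_k=\cdots=\lambda_{2k-1}<\lambda_{2k}.
\]
In particular $\mult(\lambda_k)=k$.
\end{teo}

Hence the linear order in Theorem A is the correct one for membranes. For the Schr\"odinger operator we answer \eqref{quest} completely.

\begin{teo}\label{T2}
Let $k\ge3$ and let $g$ be any smooth metric on $\Sp^2$.

\noindent\textup{(1)} For every $W$, the eigenvalues of \eqref{sph} satisfy $\mult(\lambda_k)\le k$.

\noindent\textup{(2)} There is a smooth $W$ such that $\lambda_{k-1}<\lambda_k$ and $\mult(\lambda_k)=k$.
\end{teo}

Part (1) improves Theorem A for every $k\ge4$, also when $W=0$. It follows from an inequality between the \emph{index} $n$ (the number of negative eigenvalues) and the \emph{nullity} $m$ (the dimension of the kernel). The proof is by induction and requires unbounded potentials.

\begin{teo}\label{T3}
Let $V\in L^p(\Sp^2)$ be real, with $p>1$, and let $n$ and $m$ be the index and the nullity of $-\Delta+V$ on the round sphere. Then
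\[
m\le n+1\quad\mbox{if }n\ne1,\qquad\qquad m\le3\quad\mbox{if }n=1.
\]
\end{teo}

\begin{proof}[Proof of Theorem \ref{T2} \textup{(1)}]
By uniformization we may assume that $g$ is $e^{2\varphi}$ times the round metric. For $V=e^{2\varphi}(W-\lambda_k)$ we have $n\le k-1$ and $m=\mult(\lambda_k)$. Hence $m\le\max\{k,3\}=k$.
\end{proof}

Applied to the Jacobi operator, Theorem \ref{T3} also gives the following.

\begin{cor}
An immersed minimal two-sphere in a Riemannian three-manifold, of Morse index $n\neq1$, has nullity at most $n+1$.
\end{cor}

\begin{rem}
We describe the two proofs.

For the examples, we put an electrical network in one hemisphere and its planar dual in the other. We couple them along the equator so that every pair of conjugate harmonic functions lies in the kernel. The coupling has $k-1$ terms of the wrong sign, and each of them costs one negative eigenvalue. The resulting multiple eigenvalue is a nondegenerate zero of a matrix valued map. It therefore survives when the network is replaced by a potential, and the potential by holes.

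For the upper bound we do not count nodal domains. To each pair of elements of the kernel we attach a function $H\ge0$. Adding $-2\Delta\log(H+\delta)$ to the potential changes neither the index nor the nullity. As $\delta\to0$, negative directions concentrate at the zeros of $H$, so $H$ has at most $n$ zeros. A Chern class computation on the Grassmannian of planes in the kernel then bounds $m$.
\end{rem}

\begin{rem}
Several tools are borrowed. The persistence of multiple eigenvalues under a transversality condition, and the passage from graphs to surfaces, are ideas of Arnold \cite{Ar} and Colin de Verdi\`ere \cite{CdV87,CdV88,CdV90}. The limit of many small holes is that of Cioranescu and Murat \cite{CM}. The change of potential is the classical Moutard transformation, applied twice. Taimanov and Tsarev \cite{TT} used it to produce operators with nontrivial kernel. The limit operator in Lemma \ref{bubble} is the one associated with $z^w$ in \cite{MR}. A topological obstruction of Borsuk--Ulam type was applied to $\lambda_2$ by S\'evennec \cite{Se}.
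\end{rem}

Section \ref{s2} contains two abstract lemmas. The network is built in Section \ref{s3}, and Theorems \ref{T1} and \ref{T2} (2) are proved in Section \ref{s4}. Section \ref{s5} studies the Moutard transformation, and Section \ref{s6} proves Theorem \ref{T3}. Section \ref{s7} gives an extension to membranes and lists what remains open.

\section{Properties of the reduced forms}\label{s2}

For a quadratic form $Q$ we write $n(Q)$ for its index and $m(Q)$ for the dimension of its kernel. We identify $\Sp^2$ with $\C\cup\{\infty\}$, and we extend by zero the functions in $H^1_0$ of a planar domain.

\begin{lemma}\label{deg}
Let $M_\tau$ be a smooth family of quadratic forms on $\R^d$, defined for $\tau$ near $0$ in a Euclidean space, and let $\mathcal K=\ker M_0$. Assume that
\begin{equation}\label{trans}
\iota:\tau\longmapsto\frac{d}{dt}\Big|_{t=0}M_{t\tau}\Big|_{\mathcal K}\quad\mbox{is onto the space of quadratic forms on }\mathcal K.
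\end{equation}
Then there are a compact set $T$, contained in any prescribed neighbourhood of $0$, and $\eta>0$ with the following property. If $M'_\tau$ is continuous on $T$ and $\max_T\|M'_\tau-M_\tau\|<\eta$, then for some $\tau\in T$
\[
n(M'_\tau)=n(M_0),\qquad m(M'_\tau)=m(M_0).
\]
\end{lemma}

\begin{proof}
Restricting $\tau$ to a subspace, we may assume that $\iota$ is bijective. Write forms in blocks with respect to $\mathcal K\oplus\mathcal K^\perp$. If $M$ is close to $M_0$, then $M_{22}$ is invertible and has index $n(M_0)$. Moreover $M$ is congruent to $S(M)\oplus M_{22}$, where
\[
S(M)=M_{11}-M_{12}M_{22}^{-1}M_{21}.
\]
We have $S(M_\tau)=\iota(\tau)+o(|\tau|)$. Let $T$ be a small closed ball, and then take $\eta$ small. We get $\|S(M'_\tau)-\iota(\tau)\|<\|\iota(\tau)\|$ on $\partial T$. So $\tau\mapsto S(M'_\tau)$ has degree $\pm1$ and vanishes somewhere in $T$.
\end{proof}

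Next consider forms $Q(u)=\int\gamma|\nabla u|^2+Vu^2$ on a closed subspace $X$ of $H^1(\Sp^2)$, where $\gamma>0$ and $\gamma$, $1/\gamma$, $V$ are bounded. We set $Q=+\infty$ outside $X$. Let $\ell:L^2\to\R^d$ be linear and continuous. We call $(Q,\ell)$ \emph{reducible} if $\ell(X)=\R^d$ and $Q$ is positive definite on $X\cap\ker\ell$. In this case $Q$ is coercive on $X\cap\ker\ell$, and we define the \emph{reduced form}
\[
Q^\ell(x)=\min\{Q(u):\ \ell(u)=x\},\qquad x\in\R^d.
\]
The minimizers form a $Q$-orthogonal complement of $X\cap\ker\ell$. Hence
\begin{equation}\label{same}
n(Q)=n(Q^\ell),\qquad m(Q)=m(Q^\ell).
\end{equation}
We write $Q_j\to Q$ when the following three conditions hold:
\begin{itemize}
\item[(a)] $Q_j(u)\ge c\|u\|^2_{H^1}-C\|u\|^2_{L^2}$, with $c,C>0$ independent of $j$;
\item[(b)] if $u_j\rightharpoonup u$ in $H^1$, then $\liminf Q_j(u_j)\ge Q(u)$;
\item[(c)] every $u\in X$ is the weak limit of a sequence $u_j$ with $Q_j(u_j)\to Q(u)$.
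\end{itemize}

\begin{lemma}\label{conv}
Let $Q_j\to Q$, let $\ell_j\to\ell$ in norm, and let $(Q,\ell)$ be reducible. Then $(Q_j,\ell_j)$ is reducible for large $j$, and $Q_j^{\ell_j}\to Q^\ell$.
\end{lemma}

\begin{proof}
Apply (c) to $d$ functions whose images under $\ell$ are independent. This shows that $\ell_j$ maps the domain of $Q_j$ onto $\R^d$ for large $j$.

By (a), (b) and Rellich's theorem, no sequence can satisfy
\begin{equation}\label{no}
\|u_j\|_{L^2}=1,\qquad\ell_j(u_j)\to0,\qquad\limsup Q_j(u_j)\le0 .
\end{equation}
Hence $(Q_j,\ell_j)$ is reducible for large $j$.

Fix $x\in\R^d$ and apply (c) to the minimizer for $Q^\ell(x)$. We correct the value of $\ell_j$ by adding multiples, tending to zero, of the $d$ sequences above. This gives $\limsup Q_j^{\ell_j}(x)\le Q^\ell(x)$. Since \eqref{no} is impossible, the minimizers for $Q_j^{\ell_j}(x)$ are bounded in $L^2$, and then in $H^1$. The opposite inequality follows from (b).
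\end{proof}

We shall apply Lemma \ref{conv} along convergent sequences of parameters $\tau_j\in T$. In this way it gives both continuity in $\tau$ and convergence that is uniform on $T$.

\section{A planar network with a large kernel}\label{s3}

Let $\mathcal G$ be a connected graph embedded in a closed disc, which meets the boundary circle exactly at the vertices $a_1,\dots,a_N$, listed in cyclic order. Given conductances $c_e>0$ on the edges, set
\[
\mathcal E(U)=\sum_{e=ab}c_e\big(U(a)-U(b)\big)^2 .
\]
The minimum of $\mathcal E$ with boundary values $u\in\R^N$ is attained by the harmonic extension of $u$, and we write it as $\Lambda[u]=\langle\Lambda u,u\rangle$. The \emph{response matrix} $\Lambda$ is symmetric, and its kernel consists of the constant vectors. We use one result on such networks: it concerns the critical well-connected graphs of \cite{CGV,CIM}.

\smallskip\noindent\textbf{Theorem B.} \emph{For every $N\ge2$ there is such a graph, with $N(N-1)/2$ edges, whose conductances are uniquely determined by its response matrix.}
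\smallskip

The symmetric matrices with zero row sums form a space of dimension $N(N-1)/2$. By invariance of domain and Sard's theorem, we can choose the conductances so that $c\mapsto\Lambda$ is a local diffeomorphism into this space. We fix this choice.

\begin{prop}\label{net}
For every $k\ge3$ there are a finite planar graph, possibly with multiple edges, and a family of forms
\begin{equation}\label{Mtau}
M_\tau(x)=\sum_{e=ab}c_e(\tau)(x_a-x_b)^2+\sum_ap_a(\tau)x_a^2
\end{equation}
on the functions of its vertices, with $c_e,p_a$ affine in $\tau$ and $c_e(0)>0$, such that $n(M_0)=k-1$, $m(M_0)=k$ and \eqref{trans} holds.
\end{prop}

\begin{proof}
Let $N=k-1$, and read indices modulo $N$.

\smallskip\noindent\underline{Step 1: duality.} Let $\mathcal G^*$ be the dual network. Its vertices are the faces of $\mathcal G$ in the disc, and the edge crossing $e$ has conductance $1/c_e$ (loops are discarded). Its boundary vertex $b_i$ is the face containing the arc from $a_i$ to $a_{i+1}$. These $N$ faces are distinct because $\mathcal G$ is connected. Let $\mathcal E^*$ and $\Lambda^*$ be the energy and the response matrix of $\mathcal G^*$, and set $(\partial v)_i=v_i-v_{i-1}$.

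Let $U$ be harmonic on $\mathcal G$, with boundary values $\hat u$. Its currents satisfy Kirchhoff's law at the interior vertices. So they are the jumps of a function $U^*$ on the faces, unique up to a constant. With the appropriate sign, the boundary values $v$ of $U^*$ satisfy $\partial v=\Lambda\hat u$. The increments of $U$ around an interior face add up to zero, so $U^*$ is harmonic. Also $\mathcal E^*(U^*)=\mathcal E(U)$.

Every $v\in\R^N$ arises in this way, because $\partial$ and $\Lambda$ have the same range. Hence $\Lambda^*[v]=\Lambda[\hat u]$ whenever $\Lambda\hat u=\partial v$, and
\begin{equation}\label{square}
\Lambda[u]+\Lambda^*[v]-2\langle u,\partial v\rangle=\Lambda[u-\hat u]\ge0 .
\end{equation}
The kernel of this form is $\{(u,v):\Lambda u=\partial v\}$. It has dimension $N+1$, and $(u_1,\dots,u_N,v_1)$ are linear coordinates on it.

\smallskip\noindent\underline{Step 2: the graph.} Draw $\mathcal G$ in the northern hemisphere and the mirror image of $\mathcal G^*$ in the southern one, so that the $a_i$ and the $b_i$ alternate on the equator. Insert a new vertex between $b_{i-1}$ and $a_i$ for each $i$, and take the $3N$ arcs of the equator as edges. This graph is planar.

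Let $U$ and $U^*$ now be arbitrary functions on $\mathcal G$ and $\mathcal G^*$, with boundary values $u$ and $v$, and let $y_i$ be the values at the new vertices. We define
\[
M_0=\mathcal E(U)+\mathcal E^*(U^*)-2\sum_iu_i(v_i-v_{i-1})-\sum_i(y_i+u_i+v_{i-1})^2 .
\]
The products $u_iv_{i-1}$ cancel. Apart from those in $\mathcal E$ and $\mathcal E^*$, the mixed terms are $-2u_iv_i$, $-2y_iu_i$ and $-2y_iv_{i-1}$. So $M_0$ has the form \eqref{Mtau}, with positive conductances.

As new variables take $u$, $v$, the numbers $y_i+u_i+v_{i-1}$, and the differences between $U,U^*$ and the harmonic extensions of $u,v$. Then $M_0$ is the direct sum of the form \eqref{square}, of $N$ negative squares and of a positive definite form. Hence $n(M_0)=N$ and $m(M_0)=N+1$.

\smallskip\noindent\underline{Step 3: transversality.} Let $\tau$ vary the conductances of $\mathcal G$ and the coefficients of $u_i^2$, $u_iv_i$ and $v_1^2$. On $\mathcal K=\ker M_0$ the function $U$ is harmonic, so the variation of $\mathcal E(U)$ is the variation of $\Lambda[u]$. By our choice of conductances, these variations and the $u_i^2$ span all quadratic forms in $u$.

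On $\mathcal K$ the difference $v_i-v_1$ is a linear function of $u$. So $u_iv_i$ equals $u_iv_1$ modulo quadratic forms in $u$. Together with $v_1^2$, we obtain all quadratic forms in $(u,v_1)$.
\end{proof}

From now on $T$ and $\eta$ are given by Lemma \ref{deg} for this family, with $T$ so small that $c_e>0$ on $T$.

\section{Proofs of the existence results}\label{s4}

In this section the zero order terms are integrated with respect to Lebesgue measure in $\C$. We first replace the network by a potential.

\begin{prop}\label{pot}
Let $X=H^1_0(\D)$ or $X=H^1(\Sp^2)$. There are functions $V_\tau\in C_c^\infty(\D)$ and linear maps $\ell_\tau$, continuous in $\tau\in T$ for the uniform norm and the operator norm respectively, with the following property. If $Q_\tau(u)=\int|\nabla u|^2+V_\tau u^2$ on $X$, then $(Q_\tau,\ell_\tau)$ is reducible, its reduced form is continuous in $\tau$, and
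\[
\max_T\|Q_\tau^{\ell_\tau}-M_\tau\|<\eta/2 .
\]
\end{prop}

\begin{proof}
Draw the graph in $\D$. Thicken each vertex to a disc $D_a$, and each edge $e=ab$ to a curvilinear rectangle $R_e$ with one end on $\partial D_a$ and the other on $\partial D_b$. We do this with no other contacts, and so that the interior $\mathcal O$ of the union is a Lipschitz set compactly contained in $\D$. Let $\kappa_e>0$ be the least Dirichlet integral on $R_e$ of a function equal to $0$ on one end and to $1$ on the other. For small $s>0$ we set
\[
\gamma=\begin{cases}1/s&\mbox{in }D_a,\\ c_e(\tau)/\kappa_e&\mbox{in }R_e,\\ s&\mbox{elsewhere,}\end{cases}
\qquad p=\sum_a\frac{p_a(\tau)}{|D_a|}\mathbf 1_{D_a},\qquad\ell_a(\phi)=\frac1{|D_a|}\int_{D_a}\phi ,
\]
and $q(\phi)=\int\gamma|\nabla\phi|^2+p\phi^2$. By Poincar\'e's inequality on the discs, for small $s$,
\begin{equation}\label{low}
q(\phi)\ge\frac1{2s}\sum_a\int_{D_a}|\nabla\phi|^2+\int_{\C\setminus\bigcup D_a}\gamma|\nabla\phi|^2+\sum_ap_a(\tau)\ell_a(\phi)^2 .
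\end{equation}
So $(q,\ell)$ is reducible.

Fix $x$, and let $s\to0$ and $\tau\to\bar\tau$. Take the function equal to $x_a$ on each $D_a$ and to the optimal interpolation on each $R_e$, and extend it to an element of $H^1_0(\D)$. It gives $\limsup q^\ell(x)\le M_{\bar\tau}(x)$.

By \eqref{low}, the minimizers are then bounded in $H^1(\mathcal O)$, and their weak limits equal $x_a$ on $D_a$. By \eqref{low} again and the definition of $\kappa_e$, we get $\liminf q^\ell(x)\ge M_{\bar\tau}(x)$. Hence we can fix $s$ such that $\|q^\ell-M_\tau\|<\eta/4$ on $T$.

Now mollify $\gamma$ and $p$. The mollified coefficients converge almost everywhere with uniform bounds, so (a), (b), (c) hold. By Lemma \ref{conv}, a fine enough mollification changes the reduced form by less than $\eta/4$ on $T$. Finally the substitution $u=\sqrt\gamma\,\phi$ turns the form into $Q_\tau$, with
\[
V_\tau=\frac{\Delta\sqrt\gamma}{\sqrt\gamma}+\frac p\gamma,\qquad\ell_\tau(u)=\ell\big(u/\sqrt\gamma\big).
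\]
Continuity of the reduced form follows from Lemma \ref{conv}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T2} (2)}]
Take $X=H^1(\Sp^2)$. By Lemma \ref{deg} and \eqref{same}, some $Q_\tau$ has index $k-1$ and nullity $k$. By uniformization we may assume that $g=e^{2\varphi}|dz|^2$ on $\C$. Then $W=e^{-2\varphi}V_\tau$ is smooth on $\Sp^2$, and $0$ is the required eigenvalue.
\end{proof}

Next we replace the potential by holes. Take $X=H^1_0(\D)$, and fix $\lambda$ so large that $\mu_\tau=V_\tau+\lambda\ge1$ for all $\tau\in T$. For small $h>0$, let $\mathcal P_h$ be the set of points $P\in h\mathbb Z^2$ such that the closed square of side $h$ centred at $P$ lies in $\D$. In view of \eqref{GLexp}, we choose the radii by
\begin{equation}\label{radii}
\frac{2\pi}{|\log\e_P|}=h^2\mu_\tau(P),\qquad\mbox{and set}\qquad\Omega_{h,\tau}=\D\setminus\bigcup_{P\in\mathcal P_h}\overline{B(P,\e_P)} .
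\end{equation}
Let $Q_{h,\tau}(u)=\int|\nabla u|^2-\lambda u^2$ on $H^1_0(\Omega_{h,\tau})$. The next lemma is the result of \cite{CM} in our setting, and we include its short proof.

\begin{lemma}\label{holes}
If $h_j\to0$ and $\tau_j\to\tau$ in $T$, then $Q_{h_j,\tau_j}\to Q_\tau$.
\end{lemma}

\begin{proof}
Condition (a) is clear. Write $h=h_j$. Let $w_j$ be equal to $0$ in the holes, to
\[
\frac{\log(|x-P|/\e_P)}{\log(h/2\e_P)}\qquad\mbox{for }\e_P<|x-P|<h/2,
\]
and to $1$ elsewhere. By \eqref{radii} we have $2\pi/\log(h/2\e_P)=h^2(\mu_\tau(P)+o(1))$, uniformly in $P$. Hence $w_j$ is bounded in $H^1(\D)$, and $w_j\to1$ in $L^2(\D)$.

Let $u_j\in H^1_0(\Omega_{h_j,\tau_j})$ converge weakly to $u$, and let $\varphi\in C_c^\infty(\D)$. Denote by $m_P$ the mean of $\varphi u_j$ on $\partial B(P,h/2)$. Integrating by parts in each annulus, we find
\[
\int\nabla w_j\cdot\nabla(\varphi u_j)=\sum_P\frac{2\pi\,m_P}{\log(h/2\e_P)}\longrightarrow\int\mu_\tau\varphi u .
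\]
Indeed $m_P$ differs from the mean of $\varphi u_j$ on the square centred at $P$ by at most a constant times the $L^2$ norm of $\nabla(\varphi u_j)$ on that square. The resulting total error is $O(h)$. Since $\nabla w_j\rightharpoonup0$ and $u_j\to u$ in $L^2$, it follows that
\[
\int\nabla u_j\cdot\nabla(w_j\varphi)\longrightarrow B(u,\varphi):=\int\nabla u\cdot\nabla\varphi+\mu_\tau u\varphi .
\]
The choice $u_j=w_j\varphi$ proves (c) for $u=\varphi$, and then for all $u$ by density. Expanding $\int|\nabla(u_j-w_j\varphi)|^2\ge0$ gives
\[
\liminf\int|\nabla u_j|^2\ge2B(u,\varphi)-B(\varphi,\varphi).
\]
Letting $\varphi\to u$ in $H^1_0(\D)$, we obtain (b).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
By Lemmas \ref{holes} and \ref{conv}, for small $h$ the pair $(Q_{h,\tau},\ell_\tau)$ is reducible for all $\tau\in T$. Moreover its reduced form $M'_\tau$ satisfies $\max_T\|M'_\tau-M_\tau\|<\eta$. By \eqref{radii} we may also assume that $\sum_P\e_P<\delta$.

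For fixed $h$ the radii depend continuously on $\tau$. So $M'_\tau$ is continuous, again by Lemma \ref{conv}. By Lemma \ref{deg} and \eqref{same}, there is $\tau$ such that $Q_{h,\tau}$ has index $k-1$ and nullity $k$. This means that $\lambda$ is a Dirichlet eigenvalue of $\Omega_{h,\tau}$ of multiplicity $k$, with exactly $k-1$ eigenvalues below it.
\end{proof}

\section{Estimates for the Moutard transformation}\label{s5}

From now on $\Sp^2$ carries the round metric and $V\in L^p(\Sp^2)$. We may assume that $1<p<2$. Let $Q_V(\xi)=\int|\nabla\xi|^2+V\xi^2$, with index $n(V)$ and nullity $m(V)$, and let $E$ be its kernel.

The eigenvalues of $-\Delta+V$ depend continuously on $V\in L^p$. The elements of $E$ belong to $W^{2,p}$. So they are H\"older continuous, with gradient in $L^q$, where $q=2p/(2-p)>2$. The star operator satisfies $*dx=dy$ in a conformal coordinate $x+iy$, and we write $\{s,t\}=*(ds\wedge dt)$.

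We need the expansion of Hartman and Wintner \cite{HW} in the following form.

\begin{lemma}\label{local}
Let $z=re^{i\theta}$ be a conformal coordinate centred at $x\in\Sp^2$. Near $x$ the equation $\Delta\sigma=V\sigma$ has a positive solution with $\sigma(x)=1$. For $h\in E\setminus\{0\}$ the function $\phi=h/\sigma$ is of class $C^1$. Moreover there are $\nu>0$ and a nonzero homogeneous harmonic polynomial $P$, of degree $w\ge0$, such that
\begin{equation}\label{exp}
\phi=P+O(r^{w+\nu}),\qquad\nabla\phi=\nabla P+O(r^{w-1+\nu}).
\end{equation}
\end{lemma}

\begin{proof}
On a small disc, the solution with boundary value $1$ is uniformly close to $1$. After normalization this gives $\sigma\in W^{2,p}\subset C^\nu$. Then $\dive(\sigma^2\nabla\phi)=0$, so $\phi\in C^{1,\nu}$.

The function $\phi$ is the real part of a quasiregular map. By the Stoilow factorization \cite{AIM}, it cannot vanish to infinite order unless $h\equiv0$. Now write
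\[
\Delta\phi=\dive\big((1-\sigma^2)\nabla\phi\big),\qquad1-\sigma^2=O(r^\nu).
\]
Suppose that $\phi=O(r^s)$, and decrease $\nu$ so that $s+\nu$ is not an integer. The scaled Schauder estimates give $\nabla\phi=O(r^{s-1})$. The expansion of the logarithmic potential then shows that $\phi$ is a harmonic polynomial plus a remainder $O(r^{s+\nu})$, whose gradient is $O(r^{s-1+\nu})$. Starting from $s=0$, we repeat this until the polynomial is not zero.
\end{proof}

\subsection{Invariance of index and nullity}

For $f,g\in E$ the form $g*df-f*dg$ is closed. Since the sphere is simply connected, there is a function $H$, unique up to a constant, such that
\begin{equation}\label{H}
dH=g*df-f*dg,\qquad\mbox{and hence}\qquad\Delta H=2\{f,g\}.
\end{equation}
Thus $H\in W^{2,p}$. Where $H>0$, we define
\[
V[H]=V-2\Delta\log H .
\]
Let $\widehat E$ be the space of triples $(h,a,b)$ such that
\begin{equation}\label{ab}
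h\in E,\qquad da=f*dh-h*df,\qquad db=g*dh-h*dg .
\end{equation}
It has dimension $m(V)+2$.

\begin{lemma}\label{mout}
Let $H>0$ on a connected open set. For $(h,a,b)\in\widehat E$, the function
\[
\tilde h=h-\frac{fb-ga}H
\]
solves $\Delta\tilde h=V[H]\tilde h$ on this set. The kernel of the map $(h,a,b)\mapsto\tilde h$ has dimension at most $2$.
\end{lemma}

\begin{proof}
Set $\mathcal DF=2\nabla H\cdot\nabla F-F\Delta H$. For any $F$, a direct computation gives
\begin{equation}\label{conj}
H^2\big(-\Delta+V[H]\big)(F/H)=H(-\Delta F+VF)+\mathcal DF .
\end{equation}
From \eqref{H} and \eqref{ab} we have, for any function $s$,
\begin{gather*}
\nabla H\cdot\nabla s=f\{s,g\}-g\{s,f\},\\
\nabla a\cdot\nabla s=h\{s,f\}-f\{s,h\},\qquad\nabla b\cdot\nabla s=h\{s,g\}-g\{s,h\}.
\end{gather*}
Therefore
\[
\mathcal Df=\mathcal Dg=0,\qquad\nabla a\cdot\nabla g-\nabla b\cdot\nabla f=\nabla H\cdot\nabla h-h\Delta H .
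\]
Take $F=H\tilde h=Hh-fb+ga$. Since $f\,db-g\,da=h\,dH$, we get
\begin{equation}\label{dF}
dF=H\,dh-b\,df+a\,dg .
\end{equation}
Hence $\Delta F-VF=\mathcal Dh$ and $\mathcal DF=H\mathcal Dh$. So the right-hand side of \eqref{conj} vanishes.

Suppose now that $F\equiv0$, and set $c_1=b/H$ and $c_2=-a/H$. Then $h=c_1f+c_2g$, and \eqref{dF} gives $dh=c_1df+c_2dg$. Substituting in \eqref{ab}, we find $db=c_1dH$ and $da=-c_2dH$. So $c_1$ and $c_2$ are constant. By unique continuation they determine $(h,a,b)$.
\end{proof}

\begin{prop}\label{inv}
If $H>0$ on $\Sp^2$, then $m(V[H])=m(V)$ and $n(V[H])=n(V)$.
\end{prop}

\begin{proof}
Lemma \ref{mout} gives $m(V[H])\ge m(V)$. Taking $h=0$ and constant $a,b$, we see that $\tilde f=f/H$ and $\tilde g=g/H$ lie in the new kernel. Moreover
\[
d(1/H)=\tilde f*d\tilde g-\tilde g*d\tilde f .
\]
So we can transform $V[H]$ by means of the pair $(\tilde g,\tilde f)$ and the function $1/H$, and we get back $V$. Hence the two nullities are equal.

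The potentials $V[H+t]$, $t\ge0$, form a continuous path in $L^p$, which tends to $V$ as $t\to\infty$. The nullity is constant along this path, including at the limit. Therefore no eigenvalue crosses zero, and the index is constant too.
\end{proof}

\subsection{Blow-up at the zeros of $H$}

Let $f,g\in E$ be linearly independent, and let $\psi=f+ig$. We denote by $H_\psi$ the solution of \eqref{H} with $\min H_\psi=0$, and we call its zeros the \emph{wells} of $\psi$. The function $H_\psi$ does not change when $SL_2(\R)$ acts on $(f,g)$. In particular it does not change when $\psi$ is multiplied by a complex number of modulus one.

\begin{lemma}\label{well}
At every well there are an integer $w\ge1$, called its order, and complex numbers $\alpha,\beta$ with $\kappa=\frac12(|\alpha|^2-|\beta|^2)>0$, such that
\begin{gather*}
\psi/\sigma=\alpha z^w+\beta\bar z^w+O(r^{w+\nu}),\\
H_\psi=\kappa r^{2w}+O(r^{2w+\nu}),\qquad\nabla H_\psi=\nabla(\kappa r^{2w})+O(r^{2w-1+\nu}).
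\end{gather*}
In particular there are finitely many wells. Moreover the function $V[H_\psi]$, defined away from the wells, belongs to $L^{p_0}(\Sp^2)$ for some $p_0>1$.
\end{lemma}

\begin{proof}
Let $\phi_1=f/\sigma$ and $\phi_2=g/\sigma$. Then
\begin{equation}\label{Hphi}
dH_\psi=\sigma^2(\phi_2*d\phi_1-\phi_1*d\phi_2).
\end{equation}
Subtracting a multiple of $f$ from $g$ if necessary, we may assume that the leading terms $P_1,P_2$ in \eqref{exp} are linearly independent. Let $w_1,w_2$ be their degrees. Integrating \eqref{Hphi} along rays, we get
\[
H_\psi=r^{w_1+w_2}\Big(\frac{A(\theta)}{w_1+w_2}+O(r^\nu)\Big),\qquad A=\big(P_1\partial_\theta P_2-P_2\partial_\theta P_1\big)\Big|_{r=1},
\]
and $A\not\equiv0$ by independence. If $w_1\neq w_2$, then $A$ has mean zero. So $H_\psi$ would change sign, which is impossible.

Hence $w_1=w_2=w\ge1$, and $P_1+iP_2=\alpha z^w+\beta\bar z^w$. Then $A=w(|\alpha|^2-|\beta|^2)$ is a nonzero constant, necessarily positive. The expansions follow from \eqref{exp} and \eqref{Hphi}.

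In the coordinate $z$, \eqref{H} also gives
\[
\Delta H_\psi=\Delta(\kappa r^{2w})+O\big(r^{2w-2+\nu}+r^{2w-1}|\nabla\sigma|\big).
\]
Since $\log r^{2w}$ is harmonic for $r>0$, we obtain $\Delta\log H_\psi=O(r^{\nu-2}+|\nabla\sigma|/r)$. This lies in some $L^{p_0}$ with $p_0>1$, because $\nabla\sigma\in L^q$ with $q>2$.
\end{proof}

\begin{lemma}\label{bubble}
Let $H_j\in W^{2,p}(\Sp^2)$ be positive, and let $z_j$ be a convergent sequence in a coordinate chart. Suppose that, for some $s_j>0$ and $\rho_j\to0$,
\[
s_j^{-1}H_j(z_j+\rho_j\zeta)\longrightarrow1+|\zeta|^{2w}\quad\mbox{in }C^1_{loc}(\C).
\]
Then, for large $j$, the form $Q_{V[H_j]}$ is negative definite on a space of dimension $2w-1$ of functions supported in $\{|z-z_j|\le C\rho_j\}$.
\end{lemma}

\begin{proof}
We have $Q_{V[H]}(\xi)=Q_V(\xi)+4\int\xi\,\nabla\xi\cdot\nabla\log H$. Evaluate $Q_{V[H_j]}$ on $\xi((z-z_j)/\rho_j)$, with $\xi\in C_c^\infty(\C\setminus\{0\})$. The term containing $V$ tends to zero. In the variables $\zeta=e^{t+i\theta}$ the limit is
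\[
\int\Big(\xi_t^2+\xi_\theta^2-\frac{2w^2}{\cosh^2wt}\,\xi^2\Big)dt\,d\theta .
\]
The function $Y=1/\cosh wt$ solves $-Y''-2w^2Y/\cosh^2wt=-w^2Y$. So the limit form is negative definite on the products of $Y$ with the real trigonometric polynomials of degree less than $w$. These form a space of dimension $2w-1$. It remains to cut off $Y$ for large $|t|$.
\end{proof}

\begin{prop}\label{red}
Let $\psi$ have $J$ wells, of orders $w_1,\dots,w_J$, and let $V_0=V[H_\psi]$. Then
\[
n(V)\ge n(V_0)+\sum_{i=1}^J(2w_i-1),\qquad m(V)\le m(V_0)+2J .
\]
\end{prop}

\begin{proof}
Smooth functions vanishing near the wells are dense in $H^1(\Sp^2)$. So $Q_{V_0}$ is negative definite on a space of such functions of dimension $n(V_0)$. For small $\delta>0$ the form $Q_{V[H_\psi+\delta]}$ is still negative definite on this space.

At a well of order $w$, Lemma \ref{well} allows us to apply Lemma \ref{bubble} to $H_\psi+\delta$, with $s=\delta$ and $\rho=(\delta/\kappa)^{1/(2w)}$. For small $\delta$, the $J+1$ negative spaces so obtained have pairwise disjoint supports. Proposition \ref{inv} gives the first inequality.

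For the second one, consider the triples $(h,a,b)\in\widehat E$ such that $a$ and $b$ vanish at all the wells. They form a space of dimension at least $m(V)+2-2J$. Near a well of order $w$ we have $f,g=O(r^w)$. Writing \eqref{ab} as in \eqref{Hphi}, we get $da,db=O(r^{w-1})$, and so $a,b=O(r^w)$. Hence the function $\tilde h$ of Lemma \ref{mout}, formed with $H=H_\psi$, is bounded.

Since $V_0\in L^{p_0}$, the isolated singularities of a bounded solution are removable. So $\tilde h$ lies in the kernel of $Q_{V_0}$. By Lemma \ref{mout}, $m(V_0)\ge m(V)-2J$.
\end{proof}

\section{Proof of the upper bound}\label{s6}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
We argue by induction on $n=n(V)$, for all $p>1$ at once. Let $m=m(V)$. If $m\le1$ there is nothing to prove. If $m\ge2$, Proposition \ref{red} gives $n\ge1$. This settles the cases $n=0$ and $m=2$, so we assume that $n\ge1$ and $m\ge3$.

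Fix a scalar product on $E$. Let $\mathcal T$ be the set of functions $\psi=f+ig$ with $f,g\in E$ orthonormal.

\medskip\noindent\underline{Case 1} (some $\psi\in\mathcal T$ has no well of order one).

In Proposition \ref{red} all the $w_i$ are at least $2$, so $n(V_0)\le n-3J$. The induction hypothesis gives $m(V_0)\le n(V_0)+2$. Therefore
\[
m\le n(V_0)+2+2J\le n+2-J\le n+1 .
\]

\medskip\noindent\underline{Case 2} (every $\psi\in\mathcal T$ has a well of order one).

The quotient $G=\mathcal T/S^1$ is the smooth quadric $\{\psi\cdot\psi=0\}$ in $\mathbb P(E\otimes\C)$. Let $\mathcal L$ be the line bundle on $G$ whose sections are the functions on $\mathcal T$ with $s(e^{i\theta}\psi)=e^{i\theta}s(\psi)$. It is the hyperplane bundle. So its Chern class $e\in H^2(G;\mathbb Q)$ satisfies
\begin{equation}\label{quad}
e^{m-2}\neq0 .
\end{equation}

\smallskip\noindent\emph{Step 1: following the wells.} Fix $\psi_0\in\mathcal T$ and a well $x_0$ of order one. Near $x_0$ the function $\psi/\sigma$ depends continuously on $\psi$ in $C^1$. By Lemma \ref{well}, $\psi_0/\sigma$ vanishes at $x_0$ with positive Jacobian.

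The implicit function theorem gives $\rho>0$, a neighbourhood $O$ of $[\psi_0]$ in $G$, and a continuous map $x:O\to\Sp^2$ with the following properties. The point $x(\psi)$ is the only zero of $\psi$ in the geodesic disc $B(x(\psi),2\rho)$, and the Jacobian of $\psi/\sigma$ is positive there. In particular
\[
\partial\psi:=\sigma\,\partial_z(\psi/\sigma)\,dz
\]
is not zero at $x(\psi)$. At a zero of $\psi$ this covector does not depend on $\sigma$ or on the coordinate.

The point $x(\psi)$ need not be a well of $\psi$. However, we claim that after shrinking $O$ there is $\delta_0>0$ such that
\begin{equation}\label{act}
\begin{gathered}
\mbox{for $[\psi]\in O$ and $0<\delta<\delta_0$, the form $Q_{V[H_\psi+\delta]}$ is negative}\\
\mbox{on some function supported in $B(x(\psi),\rho)$.}
\end{gathered}
\end{equation}
Indeed, let $\psi_j\to\psi_0$ and $\delta_j\to0^+$. Set $z_j=x(\psi_j)$ and $s_j=H_{\psi_j}(z_j)+\delta_j$, so that $s_j\to0^+$. Let $\alpha,\beta,\kappa$ be the constants of Lemma \ref{well} for $\psi_0$ at $x_0$, and set $\rho_j=(s_j/\kappa)^{1/2}$. Then
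\[
\rho_j^{-1}(\psi_j/\sigma)(z_j+\rho_j\zeta)\longrightarrow\alpha\zeta+\beta\bar\zeta\quad\mbox{in }C^1_{loc}(\C).
\]
By \eqref{Hphi}, Lemma \ref{bubble} applies to $H_{\psi_j}+\delta_j$ with $w=1$. Since the sequences were arbitrary, \eqref{act} follows.

Cover $G$ by finitely many such sets $O_l$, with maps $x_l$ and radii $\rho^{(l)}$. Fix $\psi$, and consider the points $x_l(\psi)$ for which $[\psi]\in O_l$. They are zeros of $\psi$. So if two of them are distinct, the corresponding discs $B(x_l(\psi),\rho^{(l)})$ are disjoint. By \eqref{act} and Proposition \ref{inv},
\begin{equation}\label{count}
\mbox{at most $n$ of the points $x_l(\psi)$ are distinct.}
\end{equation}

\smallskip\noindent\emph{Step 2: a rational function.} For $[\psi]\in O_l$, write $\partial\psi=\alpha_l\,dz$ at $x_l=x_l(\psi)$. Let $R_l$ be the meromorphic function on $\Sp^2$ whose only pole is $x_l$, with principal part
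\[
\frac1{\alpha_l(z-x_l)} .
\]
Up to an additive constant, $R_l$ is unique and independent of the coordinate $z$. Let $(t_l)$ be a partition of unity subordinate to $(O_l)$, and set
\[
R_\psi=\sum_lt_l([\psi])R_l\qquad\mbox{(modulo constants).}
\]
Terms with the same pole are positive multiples of each other, so no pole cancels. By \eqref{count}, $R_\psi$ is a nonconstant rational function of degree at most $n$. It depends continuously on $\psi$, and $R_{e^{i\theta}\psi}=e^{-i\theta}R_\psi$.

\smallskip\noindent\emph{Step 3: a section without zeros.} Let $K$ be the holomorphic cotangent bundle of $\Sp^2$, and let $c=c_1(K)$. Then $c\ne0$ and $c^2=0$. Let $\mathcal J$ be the bundle whose fibre at $y$ consists of the $n$-jets of holomorphic functions vanishing at $y$. As a topological bundle, $\mathcal J$ is isomorphic to $K\oplus K^2\oplus\cdots\oplus K^n$. Consider the compact set
\[
Z=\bigcup_l\big\{([\psi],x_l(\psi)):\ [\psi]\in\operatorname{supp}t_l\big\}\subset G\times\Sp^2 .
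\]
On $Z$, the covector $\partial\psi(y)$ defines a continuous section of $\mathcal L\otimes K$ without zeros. We extend it to a continuous section $S_1$ on $G\times\Sp^2$.

Outside $Z$, the point $y$ is not a pole of $R_\psi$. The function $R_\psi-R_\psi(y)$ is nonconstant and has degree at most $n$, so it vanishes at $y$ to order at most $n$. Hence its $n$-jet at $y$ defines a continuous section $S_2$ of $\mathcal L^{-1}\otimes\mathcal J$ without zeros outside $Z$.

Let $\chi$ be a continuous function that vanishes near $Z$ and is positive on the zero set of $S_1$. Then $(S_1,\chi S_2)$ is a nowhere vanishing section of
\[
(\mathcal L\otimes K)\oplus(\mathcal L^{-1}\otimes\mathcal J)\quad\mbox{on }G\times\Sp^2 .
\]
So the top Chern class of this bundle vanishes:
\[
0=(e+c)\prod_{j=1}^n(jc-e)=(-1)^n\left[e^{n+1}+\Big(1-\frac{n(n+1)}2\Big)c\,e^n\right].
\]
By the K\"unneth formula, the two terms in the bracket vanish separately. If $n=1$ we get $e^2=0$, and \eqref{quad} gives $m\le3$. If $n\ge2$, the coefficient of $c\,e^n$ is not zero. So $e^n=0$, and \eqref{quad} gives $m-2\le n-1$.
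\end{proof}

\section{Examples and extensions}\label{s7}

\begin{ese}
For the spherical harmonics of degree $l$ we have $V=-l(l+1)$, $n=l^2$ and $m=2l+1$. The case $l=1$ shows that the exception $n=1$ in Theorem \ref{T3} is necessary. The case $l=2$ gives $\mult(\lambda_5)=5$. So the round metric maximizes $\mult(\lambda_5)$, for which Theorem A allowed the value $7$.
\end{ese}

The upper bound passes to membranes whose eigenfunctions satisfy no quadratic relation. This is Arnold's transversality condition for perturbations by potentials.

\begin{prop}\label{stable}
Let $k\ge3$, and let $h_1,\dots,h_m$ be a basis of the eigenspace of $\lambda_k$ for \eqref{mem}. If the products $h_ih_j$, $i\le j$, are linearly independent, then $m\le k$.
\end{prop}

\begin{proof}
Let $n\le k-1$ be the number of eigenvalues below $\lambda_k$. Let $\ell(u)$ be the vector of the first $n+m$ coefficients of $u|_\Omega$ in a basis of eigenfunctions. On $H^1_0(\Omega)$ consider
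\[
Q_\tau(u)=\int_\Omega|\nabla u|^2+\Big(\sum_{i\le j}\tau_{ij}h_ih_j-\lambda_k\Big)u^2 .
\]
For small $\tau$ the pair $(Q_\tau,\ell)$ is reducible. The reduced forms are smooth in $\tau$, and they satisfy \eqref{trans} because the Gram matrix of the products is invertible.

Now define forms on $H^1(\Sp^2)$ by keeping the same potential in $\Omega$ and giving it a constant value $t$ on $\Sp^2\setminus\Omega$. Since $\Omega$ is smooth, these forms converge to $Q_\tau$ as $t\to+\infty$, in the sense of Section \ref{s2}. By Lemmas \ref{conv} and \ref{deg}, some bounded potential on $\Sp^2$ has index $n$ and nullity $m$. Theorem \ref{T3} gives $m\le k$.
\end{proof}

\begin{rem}
Three questions are not settled here.
\begin{itemize}
\item For general membranes, Theorems A and \ref{T1} place the maximal multiplicity between $k$ and $2k-2$. We expect the value $k$, but we prove the upper bound only under the hypothesis of Proposition \ref{stable}.
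\item Our domains have many holes. We do not know whether linear growth occurs for simply connected domains.
\item Theorem \ref{T2} (1) applies to the Laplace--Beltrami operator, but the examples in Theorem \ref{T2} (2) use a potential. We do not know the maximal multiplicity for large $k$ when $W=0$.
\end{itemize}
\end{rem}

\end{document}
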